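# Chaotic time-periodic Euler flows with stationary boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that a planar ideal fluid can be chaotic without being stirred. For every finite $k\ge3$ we construct time-periodic $C^k$ solutions of the unforced Euler equations, with stationary boundaries, whose period map has a transverse homoclinic point and hence positive topological entropy. Such flows exist in every smooth planar region with at least $4k+16$ holes, and in certain simply connected regions with analytic boundary. This answers a question of Boyland. The vorticity is constant outside a small oscillating core, in which all particles circulate with the same Diophantine frequency. We also answer Boyland's realization question in the negative: some smooth area-preserving diffeomorphisms are not topologically conjugate to the period map of any Euler flow, stirred or not.

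## §1 Introduction

The period map of a time-periodic planar flow preserves area, and chaos in such maps is the standard explanation of efficient mixing ([A]). In the familiar examples the periodicity is imposed from outside, by stirring rods or an applied strain. This paper is about an ideal fluid left alone in a fixed container. Its subject is the following question of Boyland ([Bd1], Question 4).

**Question 1:** *Can a classical, time-periodic solution of the Euler equations in a planar region with stationary boundaries have chaotic particle motion?*

As in [Bd1], classical means that the velocity is $C^k$ with $k\ge3$, and chaotic means that the period map has positive topological entropy.

The obstacle is that the vorticity is a first integral of the period map. Brown and Samelson [BS] observed that this excludes chaos when the vorticity is analytic and nonconstant. Boyland proved the same when it has finitely many critical points. He also showed that a flow with constant vorticity can be made chaotic by moving the boundaries, but is steady if they are at rest ([Bd1], [Bd2]). A chaotic example must therefore have degenerate vorticity in one part of the fluid and varying vorticity in another, and the second part must be exactly integrable.

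Many periodic Euler flows are now known. The rotating vortices of [CCG] and [GHS] are steady in a moving frame, and the solutions of [CF] consist of uniformly translating radial vortices. These have zero entropy. Non-rigid periodic and quasi-periodic *vortex patches* have been constructed by KAM methods ([BHM], [HHM], [HHR], [FHM]; see the survey [G]). The closest in setting is [HHR], where a small patch moves periodically in a bounded region. A patch has discontinuous vorticity, and only its boundary curve has to return. A classical solution requires a continuum of level curves to return at once.

Chaotic particle motion is known for vortices in an imposed strain or shear ([RLW], [PW]), for randomly forced viscous fluids ([BBP]), and for steady three-dimensional Euler flows ([BFP]). To our knowledge Question 1 has remained open.

Our main result, Theorem 8, answers it affirmatively for every finite $k$. Every smooth region with at least $4k+16$ holes carries a periodic $C^k$ Euler flow with a horseshoe, and so do some simply connected regions with analytic boundary. The vorticity can be taken arbitrarily $C^k$-close to a constant. We do not obtain $k=\infty$.

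Theorem 1 concerns the other main question of [Bd1], Question 2 there, which asks whether Euler flows realize all area-preserving dynamics up to topological conjugacy. A short argument shows that they do not.

The construction starts in §3 from a steady flow of constant vorticity that has an elliptic center and, elsewhere, a homoclinic loop. We put a weak vortex, the *core*, near the center. Its oscillation splits the loop. The difficulty is to make this oscillation exactly periodic, since the level curves of a vortex normally rotate at different rates and a dense set of them resonates.

We remove the resonances by making the core *isochronous*: all its level curves rotate at one rate. This is possible because the average of a harmonic function over a family of ellipses need not be constant, so the background can cancel the shear of the core. We choose the common rotation number to be a quadratic irrational. The small divisors then cost exactly the two derivatives that the Green's function gains. The equation for the core is set up in §4 and solved in §5, and §6 completes the proof.

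Isochronous steady flows go back to Yudovich; see [DE]. The iteration is Moser's [Mo], with an approximate inverse in the manner of Zehnder [Z] and the moving frame of [LGJV]. Badly approximable frequencies are used in a similar way in [Ba]. We include the details, so no background in KAM theory is needed.

## §2 Euler diffeomorphisms

A *fluid region* $M$ is a compact connected subset of the plane with smooth boundary. Let $R_\varphi$ be rotation by the angle $\varphi$, and put $J=R_{\pi/2}$. The velocity field $X=J\nabla\Psi$ has vorticity $\Delta\Psi$. By the Helmholtz–Kelvin theorem ([Bd1], Theorem 2), an incompressible motion of $M$ is an Euler flow exactly when it transports its vorticity and keeps constant its circulation around each boundary curve.

Following [Bd1], an *Euler diffeomorphism* is the time-$T$ map $f=\phi_T$ of an Euler flow $\phi_t$ whose velocity is $T$-periodic and at least $C^3$. In this section the boundaries may move periodically. The initial vorticity $\omega_0$ satisfies $\omega_0\circ f=\omega_0$.

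**Theorem 1:** *Every fluid region has a $C^\infty$ area-preserving diffeomorphism that is not topologically conjugate to any Euler diffeomorphism.*

**Proof:** Take a closed round disc $\mathcal D$ in the interior of the region, with center $o$ and radius $\varrho$. Let $\Sigma$ be the union of one radius of $\mathcal D$ and, for each $j\ge2$, the segment from $o$ of length $\varrho/j$ that makes angle $1/j$ with this radius. The set $\operatorname{int}\mathcal D\setminus\Sigma$ is open, connected, simply connected and dense in $\mathcal D$. By [GS] it is the image of a round open disc under an area-preserving diffeomorphism.

Katok ([K], Theorem A and §1) constructed area-preserving Bernoulli diffeomorphisms of the disc that approach the identity at the boundary, with all derivatives, as fast as one prescribes. Transplanting a sufficiently flat one gives a $C^\infty$ area-preserving diffeomorphism $g$. It is the identity on $\Sigma$ and outside $\mathcal D$, and it has an orbit dense in $\mathcal D$.

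Suppose that $f=hgh^{-1}$ is an Euler diffeomorphism, and put $O=h(\operatorname{int}\mathcal D)$. Since $\omega_0$ is continuous and invariant, it is constant on $O$. The components of the velocity at time $t$ are therefore harmonic on $\phi_t(O)$, and so $f$ is real analytic on $O$.

The fixed points of $f$ thus form a proper analytic subset of the connected planar set $O$. Near $h(o)$ such a set is contained in finitely many arcs that meet only at $h(o)$ (see [KP]). But it contains $h(\Sigma)\cap O$, which has infinitely many arcs meeting only at $h(o)$. This is a contradiction. ∎

## §3 Steady flows with constant vorticity

From now on all boundaries are stationary. We fix $k\ge3$ and put
$$p=k+1,\qquad n=k+2.$$

Let $G(q,q')$ be the hydrodynamic Green's function of $M$. Thus $\Delta_qG=\delta_{q'}$, $G$ vanishes on the outer boundary, and on each inner boundary it is constant and has zero flux. It is symmetric, and $G-\frac1{2\pi}\log|q-q'|$ is smooth in the interior. We write $G\varpi=\int G(\cdot,q')\varpi(q')\,dq'$.

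A *background* is a function $\Psi$ with $\Delta\Psi=2$ that is constant on each boundary curve. Suppose that $\varpi(t,q)$ is $C^k$, is supported in a compact subset of the interior, and is transported by
$$X=J\nabla(\Psi+G\varpi).\tag{1}$$
Then $X$ is a $C^k$ Euler flow with vorticity $2+\varpi$, because $G\varpi$ does not change the circulations around the holes.

We need backgrounds whose Taylor coefficients can be adjusted at two points. Let $a=(h_0,h_1)$ range over pairs of harmonic polynomials without constant term, of degrees at most $2n+1$ and $3$ respectively.

**Definition of flexible families:** *A flexible family consists of regions $M_a$ and backgrounds $\Psi_a$, depending smoothly on $a$ near $0$, and two interior points $q_0\ne q_1$. Each point is the origin of its own positively oriented Cartesian coordinates $z=x+iy$. For some constant $c>0$ we require:*

- **(F1)** *At $q_0$, $\ \Psi_a=\mathrm{const}+y^2+h_0+O(|z|^{2n+2})$.*
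- **(F2)** *At $q_1$, $\ \Psi_a=\mathrm{const}+y^2+\frac c3\operatorname{Re}z^3+h_1+O(|z|^4)$.*
- **(F3)** *The Green's functions $G_a$ of $M_a$ satisfy $\partial_x\partial_{x'}G_0(q_1,q_0)\ne0$, where primes refer to the coordinates at $q_0$.*

**Lemma 2:**

*(a) If $M$ has $m\ge4k+16$ holes, there is a flexible family with $M_a=M$ for all $a$.*

*(b) There is a flexible family of simply connected regions with analytic boundary.*

**Proof:** For (a), let $H_1,\dots,H_m$ be the harmonic measures of the inner boundaries, and put $f_j=\partial_xH_j-i\partial_yH_j$. These holomorphic functions are independent over $\mathbb R$. Each $f_j\,dz$ is imaginary along $\partial M$, so the real and imaginary parts of the coefficients of a complex relation give two real relations. Hence the $f_j$ are also independent over $\mathbb C$. So are the functions $\tilde f_j(z)=\overline{f_j(\bar z)}$.

For $\Gamma\in\mathbb C^m$ put $f_\Gamma=\sum\Gamma_jf_j$ and $\tilde f_\Gamma=\sum\Gamma_j\tilde f_j$. Consider the $4n+8=4k+16$ linear functionals
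$$f_\Gamma^{(i)}(q_0),\ \ \tilde f_\Gamma^{(i)}(\tilde q_0)\quad(0\le i\le2n),\qquad f_\Gamma^{(i)}(q_1),\ \ \tilde f_\Gamma^{(i)}(\tilde q_1)\quad(0\le i\le2).$$
They are independent for some choice of the four points. Indeed, choose the points one at a time, work on the common kernel of the functionals already chosen, and use that independent holomorphic functions have a Wronskian that is not identically zero.

Some maximal minor is therefore a nonzero holomorphic function of $(q_0,\tilde q_0,q_1,\tilde q_1)$. It cannot vanish on an open piece of the maximally real set $\tilde q_0=\bar q_0,\ \tilde q_1=\bar q_1$. It follows that for a dense open set of pairs $(q_0,q_1)$, the sums $\sum\Gamma_jH_j$ with $\Gamma$ *real* realize all harmonic jets, up to constants, of order $2n+1$ at $q_0$ and order $3$ at $q_1$.

Choose such a pair with $q_1$ close to $q_0$. The matrix $\nabla\nabla'G(q_1,q_0)$ is then nonzero, because of the logarithmic singularity, and we pick the two $x$-axes so that (F3) holds. Adding $\sum\Gamma_jH_j$ to any background, with $\Gamma$ a suitable affine function of $a$, gives (F1) and (F2).

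For (b), take a real polynomial $Q$ with $Q'(z)=z^{2n+1}(z-1)^2$ and $Q(1)<0$. On the real line $Q$ has exactly two zeros, both simple, one on each side of $[0,1]$. Put $\Psi_0=y^2+c\operatorname{Re}Q(z)$. With $y=\sqrt c\,Y$ we have
$$\Psi_0/c=Y^2+Q(x)+O(c)$$
in $C^1$ on compact sets. For small $c$, the zero set of $\Psi_0$ thus contains a regular closed curve around $[0,1]$, symmetric about the real axis. Fix such a $c$, and let $M_0$ be the region that this curve bounds.

Conditions (F1) and (F2) hold for $a=0$ at $q_0=0$ and $q_1=1$. Hermite interpolation gives a harmonic polynomial, linear in $a$, with jets $h_0$ and $h_1$ at these points. Add it to $\Psi_0$ to get $\Psi_a$, and let $M_a$ be bounded by the nearby zero curve.

Finally, map $M_0$ conformally onto the unit disc, preserving the real axis. At real points $s\ne s'$ of the disc,
$$\partial_s\partial_{s'}\log\Big|\frac{s-s'}{1-ss'}\Big|=\frac1{(s-s')^2}+\frac1{(1-ss')^2}>0 .$$
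This gives (F3). ∎

Fix a flexible family. For small $\lambda>0$ put
$$a_\lambda=\big(\tfrac12\lambda^2\operatorname{Re}z^2,\ -c\lambda^4\operatorname{Re}z\big).$$
At $q_0$ the quadratic part of $\Psi_{a_\lambda}$ is $\frac12(\lambda^2x^2+(2-\lambda^2)y^2)$. Its value at the point $A\zeta$ is $\frac\alpha2|\zeta|^2$, where
$$\alpha=\lambda\sqrt{2-\lambda^2},\qquad A=\operatorname{diag}(A_1,A_2),\qquad A_1A_2=1,\qquad \frac{A_2}{A_1}=\frac{\lambda}{\sqrt{2-\lambda^2}}.$$

A weak vortex displaced from $q_0$ travels around a small copy of the ellipse $AR_{\alpha t}(1,0)$. Far away it produces a multiple of the oscillating stream function $\operatorname{Re}(e^{i\alpha t}\Theta)$, where
$$\Theta(q)=(A_1\partial_{x'}-iA_2\partial_{y'})\,G_{a_\lambda}(q,q_0).\tag{2}$$

**Lemma 3:** *For small $\lambda>0$, the field $J\nabla\Psi_{a_\lambda}$ has a hyperbolic stagnation point with a homoclinic orbit $\gamma$ near $q_1$, and*
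$$\mathcal I:=\int_{-\infty}^{\infty}e^{i\alpha t}\,\frac{d}{dt}\Theta(\gamma(t))\,dt\ne0.$$

**Proof:** At $q_1$ put $x=\lambda^2x_1$, $y=\lambda^3y_1$ and $t_1=\lambda t$. By (F2) the motion is Hamiltonian in these variables, with Hamiltonian
$$y_1^2+c\,(x_1^3/3-x_1)+O(\lambda^2).$$
For $\lambda=0$ there is a homoclinic orbit with $x_1=-1+3\operatorname{sech}^2(\sqrt c\,t_1)$. A homoclinic loop of an autonomous planar Hamiltonian persists under small perturbations of the Hamiltonian, with uniform exponential decay.

As $\lambda\to0$ we have $\alpha/\lambda\to\sqrt2$ and $A_2/A_1\to0$. By dominated convergence,
$$\frac{\mathcal I}{A_1\lambda^2}\longrightarrow\partial_x\partial_{x'}G_0(q_1,q_0)\int e^{i\sqrt2\,t_1}\frac{d}{dt_1}\Big(3\operatorname{sech}^2(\sqrt c\,t_1)\Big)\,dt_1 .$$
The limit is nonzero by (F3), since the Fourier transform of $\operatorname{sech}^2$ has no real zeros. ∎

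## §4 The equation for a periodic core

Fix $\lambda$ as in Lemma 3. The core will have size $\varepsilon$ and strength $\delta=\varepsilon^{2n-1}$. Constants may depend on $k$, $\lambda$ and the family, but never on $\varepsilon$.

Put $\beta=\alpha/\delta$. We use only those $\varepsilon$ for which $\beta\in\sqrt2+\mathbb N$; they form a sequence tending to $0$. For integers $l\ne0$ and $j$ we have $|l\sqrt2+j|\ge1/(4|l|)$. Treating the cases $|j|\le|l|\beta/2$ and $|j|>|l|\beta/2$ separately gives
$$|l\beta+j|\ge\frac{\beta}{8(1+|j|)}\qquad(l\ne0).\tag{3}$$

Let $\langle\cdot\rangle$ denote the average over $\varphi\in\mathbb T=\mathbb R/2\pi\mathbb Z$. As a complex number,
$$AR_\varphi\zeta=c_+e^{i\varphi}\zeta+c_-e^{-i\varphi}\bar\zeta,\qquad c_\pm=\tfrac12(A_1\pm A_2),\qquad c_+>c_->0.$$
The average of its $2j$-th power is $\binom{2j}{j}(c_+c_-)^j|\zeta|^{2j}$. Hence for $b\in\mathbb R^n$ there is a harmonic polynomial $P_b$, linear in $b$, of degree at most $2n$ and without constant term, that satisfies the first of the identities
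$$\langle P_b(AR_\varphi\zeta)\rangle=\sum_{j=1}^nb_j|\zeta|^{2j},\qquad\langle\log|AR_\varphi\zeta|\rangle=\log|\zeta|+\log c_+ .\tag{4}$$
The second follows from Jensen's formula.

We use the background with parameter
$$a=a_\lambda+\big(\delta\varepsilon^2P_b(\cdot/\varepsilon),\,0\big),$$
so that $a-a_\lambda=O(\varepsilon)$ for bounded $b$. In the coordinates at $q_0$, write
$$q=\varepsilon AR_\varphi\zeta,\qquad\varphi=\alpha t,\qquad\varpi(t,q)=\delta\,W(\varphi,\zeta).\tag{5}$$
This change of variables removes the quadratic part of $\Psi_{a_\lambda}$. In the slow time $\tau=\delta t$ we have $\varphi=\beta\tau$. Up to a function of $\varphi$, the Hamiltonian of (1) becomes
$$P_b(AR_\varphi\zeta)+\varepsilon\rho(\varphi,\zeta,b)+\int\mathcal G(\varphi,\zeta,\zeta')\,W(\varphi,\zeta')\,d\zeta',$$
where
$$\mathcal G=\tfrac1{2\pi}\log|AR_\varphi(\zeta-\zeta')|+\varepsilon\rho'(\varphi,\zeta,\zeta',b).$$
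Here $\rho$ comes from the remainder in (F1), and $\rho'$ from the regular part of $G_a$. For $|\zeta|,|\zeta'|\le3$ and bounded $b$, both are bounded with all their derivatives, uniformly in $\varepsilon$.

We label the particles of the core by points $z=(z_1,z_2)$ of the closed unit disc $B$, with polar coordinates $(r,\vartheta)$. The unknown is $u=(K,v,b,\kappa)$, where:

- $K:\mathbb T\times B\to\mathbb R^2$ is close to $\mathrm{id}(\varphi,z)=z$;
- $v$ is a radial function on $B$, which defines the vorticity profile $w=(1-r^2)^pv$;
- $b\in\mathbb R^n$ and $\kappa\in\mathbb R^2$.

The vector $\kappa$ is an artificial forcing, which we shall remove at the end. Put $D=\beta\partial_\varphi+\partial_\vartheta$ and
$$H_u(\varphi,\zeta)=P_b(AR_\varphi\zeta)+\kappa\cdot\zeta+\varepsilon\rho+\int_B\mathcal G(\varphi,\zeta,K(\varphi,z'))\,w(z')\,dz'.$$
Gradients and compositions always refer to the space variable. The equation to be solved is $F(u)=0$, where
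$$F(u)=(E,I),\qquad E=DK-(J\nabla H_u)\circ K,\qquad I=\det\nabla K-1 .\tag{6}$$

If $F(u)=0$, then each curve $\tau\mapsto K(\beta\tau,R_\tau z)$ is a trajectory of $H_u$. Since $w$ is radial, the function $W=w\circ K^{-1}$, extended by zero, is transported. If also $\kappa=0$, then (5) and (1) give an Euler flow of period $2\pi/\alpha$.

We next linearize (6). Put
$$\Lambda f(\varphi,z)=\int_B\mathcal G(\varphi,K(\varphi,z),K(\varphi,z'))\,f(\varphi,z')\,dz',\qquad K^\sharp=(\det\nabla K)(\nabla K)^{-1}.$$
For any function $f$ we have $K^\sharp\,(J\nabla f)\circ K=J\nabla(f\circ K)$. Write a variation of $u$ as $\dot u=(\dot K,\dot v,\dot b,\dot\kappa)$, and put
$$\dot K=(\nabla K)\xi,\qquad \dot w=(1-r^2)^p\dot v,\qquad\mathcal L\xi=D\xi-J\xi .$$

The zero extension of $w$ is $C^3$, so the chain rule applies to $H_u$. Differentiating $E$ in $z$ gives
$$\nabla E=D\nabla K+(\nabla K)J-\big((\nabla J\nabla H_u)\circ K\big)\nabla K .$$
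Consequently
$$\dot E=(\nabla K)\mathcal L\xi-(J\nabla\dot H)\circ K+(\nabla E)\xi,\qquad\dot I=\operatorname{div}\big((1+I)\xi\big).\tag{7}$$
Here $\dot H$ is the variation of $H_u$ at fixed $\zeta$. Since $w=0$ on $\partial B$, integration by parts gives
$$\dot H\circ K=\Lambda\big(\dot w-\operatorname{div}(w\xi)\big)+(\partial_bH_u\cdot\dot b)\circ K+\dot\kappa\cdot K.\tag{8}$$
The formula for $\nabla E$ and the Piola identity also give
$$\operatorname{div}(K^\sharp E)=\operatorname{tr}(K^\sharp\nabla E)=DI.\tag{9}$$

For integers $s\ge0$, let $\|\cdot\|_s$ be a rotation-invariant Hilbert norm on $H^s(\mathbb T\times B)$. The Fourier modes in $(\varphi,\vartheta)$ are then orthogonal. Put
$$\|f\|_{s,j}=\sum_{i\le j}\|\nabla^if\|_s,\qquad s_0=p+1,\qquad d=4p.$$
Only Sobolev indices up to about $60d$ will occur. We use freely the interpolation inequalities and Moser's estimates for products and for composition with smooth functions ([Mo]).

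Let $\mathcal N_\varphi$ be convolution in $z$ with $\frac1{2\pi}\log|AR_\varphi z|$, and let $\mathcal N$ be convolution with $\frac1{2\pi}\log|z|$. Functions on $B$ are extended by zero.

**Lemma 4:** *Let $s_0\le s\le60d$, let $b$ be bounded, and let $\|K-\mathrm{id}\|_{s_0+2}$ be small enough. Then $\|\mathcal N_\varphi f\|_{s,2}\le C\|f\|_s$, and*
$$\|(\Lambda-\mathcal N_\varphi)f\|_{s,2}\le C\big(\varepsilon+\|K-\mathrm{id}\|_{s_0+2}\big)\|f\|_s+C\|K-\mathrm{id}\|_{s+2}\|f\|_{s_0}.$$
*As an operator between these norms, $\Lambda$ depends smoothly on $(K,b)\in H^{s+2}\times\mathbb R^n$. Its first two derivatives are bounded on bounded sets, uniformly in $\varepsilon$.*

**Proof:** The part of $\Lambda$ that comes from $\varepsilon\rho'$ has a smooth kernel and is covered by Moser's estimates. We discard it.

Let $B'$ be the disc of radius $2$. In this proof, norms on $B'$ are sums of the norms on $B$ and on $B'\setminus B$. For a constant-coefficient elliptic operator of second order, the volume potential of a piecewise $H^j$ density is piecewise $H^{j+2}$. This is classical regularity for transmission problems ([Mc], Chapter 4).

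The operator $\mathcal N_\varphi$ is conjugate to the $\varphi$-independent operator $\mathcal N_0$ by the smooth change of variables $(\varphi,z)\mapsto(\varphi,R_\varphi z)$. Therefore
$$\|\mathcal N_\varphi f\|_{s,j+2}\le C\|f\|_{s,j}\qquad(j=0,1).$$

Use a fixed Sobolev extension operator to extend $K$ to a diffeomorphism of the plane equal to the identity outside $B'$. The formula for $\Phi=\Lambda f$ then makes sense for all $z$, and a change of variables gives
$$\operatorname{div}(\mathcal A\nabla\Phi)=f\mathbf 1_B,\qquad\mathcal A=(\det\nabla K)(AR_\varphi\nabla K)^{-1}(AR_\varphi\nabla K)^{-T}.$$
Let $\mathcal B$ be $\mathcal A$ minus its value for $K=\mathrm{id}$. It is supported in $B'$, and $\|\mathcal B\|_{s+1}\le C\|K-\mathrm{id}\|_{s+2}$. We have
$$\Phi=\mathcal N_\varphi f+\mathcal S\Phi,\qquad\mathcal S\Phi=-\operatorname{div}\mathcal N_\varphi(\mathcal B\nabla\Phi).$$
Indeed, the difference of the two sides is harmonic in the variable $AR_\varphi z$ and tends to zero at infinity.

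For each $\varphi$, the operator $\mathcal S$ is a contraction of $H^1(B')$. Hence $\Phi=\sum_{j\ge0}\mathcal S^j\mathcal N_\varphi f$. The product estimate gives
$$\|\mathcal S\Phi\|_{s,2}\le C\|\mathcal B\|_{s_0+1}\|\Phi\|_{s,2}+C\|\mathcal B\|_{s+1}\|\Phi\|_{s_0,2}.$$
With $\eta=C\|\mathcal B\|_{s_0+1}\le\frac12$, induction yields
$$\|\mathcal S^j\Phi\|_{s,2}\le\eta^j\|\Phi\|_{s,2}+Cj\eta^{j-1}\|\mathcal B\|_{s+1}\|\Phi\|_{s_0,2}.\tag{10}$$
Summing over $j\ge1$ proves the estimate. Smoothness follows because $(1-\mathcal S)^{-1}$ is bounded, $\mathcal S$ is linear in $\mathcal B$, and $\mathcal B$ is a smooth function of $\nabla K$. ∎

## §5 Existence of a periodic core

We begin with the averaged problem, for which (4) provides radial solutions. For $\mu>0$ let $w_\mu=\mu(1-r^2)^p$. On $B$ the potential $\mathcal Nw_\mu$ is a polynomial of degree $n$ in $r^2$. Define $b(\mu)$ by
$$\mathcal Nw_\mu+\sum_{j=1}^nb_j(\mu)r^{2j}=\tfrac12r^2+\mathrm{const}\quad\text{on }B.\tag{11}$$
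This says that the averaged motion of the core is a rigid rotation.

Put $V_\mu=-w_\mu'/r=2p\mu(1-r^2)^{p-1}$, and consider the operator $f\mapsto-\mathcal N(V_\mu f)$. On functions $f(r)e^{\pm ij\vartheta}$ with $j\ge1$, it acts in $L^2(V_\mu r\,dr)$ by the positive symmetric kernel
$$\frac1{2j}\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^j .$$
Its norm on the mode $j$ is proportional to $\mu$, and is at most $1/j$ times its norm on the mode $1$. Choose $\mu_*$ so that the norm on the mode $1$ equals one, and put
$$V_*=V_{\mu_*},\qquad\mathcal Tf=-\mathcal N(V_*f).$$

Apply the Perron–Frobenius theorem for positive kernels. On functions of zero angular mean, the kernel of $1-\mathcal T$ is spanned by
$$U=U_0(r)\cos\vartheta\quad\text{and}\quad U_0(r)\sin\vartheta,\qquad U_0>0 .$$
These functions are smooth on $B$, because $\mathcal T$ gains two derivatives. We put $c_0=\int_BV_*Uz_1\,dz>0$.

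**Lemma 5:** *Let $g$ be a function on $B$, and let $s\ge s_0$.*

*(a) If $g$ has zero angular mean, there are $f$ of zero angular mean and $\dot\kappa\in\mathbb R^2$ such that*
$$(1-\mathcal T)f-\dot\kappa\cdot z=g,\qquad\|f\|_s+|\dot\kappa|\le C\|g\|_s .$$
*For $g=U$, the solution $f=U_1$ lies in the modes $\pm1$, and $\dot\kappa=(\kappa_*,0)$ with $\kappa_*\ne0$.*

*(b) If $g$ is radial, there are a radial $\dot w=(1-r^2)^p\dot v$, a vector $\dot b$ and a constant $\dot c$ such that*
$$\mathcal N\dot w+\sum\dot b_jr^{2j}+\dot c=g,\qquad\|\dot w\|_s+|\dot b|+|\dot c|\le C\|g\|_{s+2}.$$

*In both cases the solution is linear in $g$ and independent of $s$.*

**Proof:** The operator $\mathcal T$ is compact on $H^s(B)$ and symmetric for the weight $V_*$. The range of $1-\mathcal T$ is therefore the weighted orthogonal complement of its kernel. Since $c_0>0$, a unique $\dot\kappa$ puts $g+\dot\kappa\cdot z$ in the range. We take $f$ orthogonal to the kernel. For $g=U$ this gives $\kappa_*=-c_0^{-1}\int V_*U^2$.

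For (b), put $\dot b_n=0$ and
$$\dot w=\Delta g-\sum_{j=1}^p4j^2\dot b_jr^{2j-2}.$$
There is a unique choice of $\dot b_1,\dots,\dot b_p$ for which $\dot w$ and its first $p-1$ radial derivatives vanish at $r=1$. Then $g-\mathcal N\dot w-\sum\dot b_jr^{2j}$ is radial and harmonic on $B$, so it is constant. ∎

Taylor's formula at $r=1$ also gives $\|\dot v\|_s\le C\|\dot w\|_{s+p}$.

We measure the unknowns by
$$|u|_s=\|K\|_s+\beta\|\partial_\varphi K\|_s+\|v\|_s+|b|+|\kappa| .$$
Let $\mathcal O$ be the convex set of $u$ with $|u|_{51d}<\infty$ and
$$\|K-\mathrm{id}\|_{2d}+\|v-\mu_*\|_{2d}+|b-b(\mu_*)|+|\kappa|<r_0,\qquad\beta\|\partial_\varphi K\|_{2d}<C_0 .$$
The small constant $r_0$ is chosen in Lemma 6, independently of $C_0$. The constant $C_0$ is chosen in Proposition 7.

We can write
$$E=DK-(K^\sharp)^{-1}J\nabla(H_u\circ K),\qquad H_u\circ K=\Lambda w+P_b(AR_\varphi K)+\kappa\cdot K+\varepsilon\rho\circ K .$$
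The large factor $\beta$ occurs only in the linear term $DK$. So for $u,u+y\in\mathcal O$ and $0\le s\le50d$, Lemma 4 gives
$$\begin{gathered}\|F(u)\|_s\le C(1+|u|_{s+d}),\\ \|F(u+y)-F(u)-F'(u)y\|_0\le C|y|_d^2 .\end{gathered}\tag{12}$$
Likewise $\|F'(u)y\|_0\le C|y|_d$ for every $y$.

The next lemma provides the Newton step.

**Lemma 6:** *If $r_0$ and $\varepsilon$ are small, then for each $u\in\mathcal O$ there is a correction $\dot u$ such that*
$$|\dot u|_s\le C\big(\|F(u)\|_{s+d}+|u|_{s+d}\|F(u)\|_d\big)\qquad(0\le s\le49d),$$
$$\|F(u)+F'(u)\dot u\|_0\le C\|F(u)\|_d^2 .$$
*The map $u\mapsto\dot u$ is continuous from $|\cdot|_{2d}$ to $|\cdot|_0$.*

**Proof:** We first reduce the problem to a scalar equation. The operator
$$\mathcal Pf(z)=z\int_0^1t\,f(tz)\,dt$$
is bounded on every $H^s$. It satisfies $\operatorname{div}\mathcal Pf=f$ and $\mathcal L\mathcal P=\mathcal PD$. Let $Y=K^\sharp E$. By (9), the field
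$$Y-\mathcal L\mathcal PI=Y-\mathcal P\operatorname{div}Y$$
is divergence free. It therefore equals $-J\nabla g$, where $g$ has zero mean over $B$ for each $\varphi$ and $\|g\|_{s,2}\le C\|Y\|_{s+2}$.

We look for $\xi$ in the form
$$\xi=-\mathcal PI+J\nabla\chi,\qquad\chi=D^{-1}h,$$
where $h$ and $\chi$ have zero mean in $(\varphi,\vartheta)$ at each radius. Put $V=-w'/r$. Then $\mathcal LJ\nabla\chi=J\nabla h$ and $\operatorname{div}(wJ\nabla\chi)=V\partial_\vartheta\chi$. For $y=(h,\dot w,\dot b,\dot\kappa,\dot c)$ define
$$Ly=h-\Lambda(\dot w-V\partial_\vartheta D^{-1}h)-(\partial_bH_u\cdot\dot b)\circ K-\dot\kappa\cdot K-\dot c .$$

Suppose that we can solve
$$Ly=g+\Lambda\operatorname{div}(w\mathcal PI).\tag{13}$$
By (8) we then have $Y+\mathcal L\xi=J\nabla(\dot H\circ K)$. Also $\operatorname{div}\xi=-I$. So (7) gives
$$K^\sharp(E+\dot E)=I\,\mathcal L\xi+K^\sharp(\nabla E)\xi,\qquad I+\dot I=\operatorname{div}(I\xi).\tag{14}$$
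Both right-hand sides are quadratic.

To solve (13), give $y$ the norm
$$\|y\|_{(s)}=\|h\|_{s,2}+\|\dot w\|_s+|\dot b|+|\dot\kappa|+|\dot c|,$$
and compare $L$ with
$$L_0y=h-\mathcal N_\varphi(\dot w-V_*\langle h\rangle)-P_{\dot b}(AR_\varphi z)-\dot\kappa\cdot z-\dot c .$$
By (4), after a shift of $\dot c$,
$$\langle L_0y\rangle=\big[(1-\mathcal T)\langle h\rangle-\dot\kappa\cdot z\big]-\Big[\mathcal N\dot w+\sum\dot b_jr^{2j}+\dot c\Big].$$
Given $L_0y$, Lemma 5 supplies $\langle h\rangle,\dot\kappa,\dot w,\dot b$ and $\dot c$. The remaining part of the equation then gives $h-\langle h\rangle$ explicitly. Thus $L_0$ has a right inverse $\mathcal R$, independent of $s$ and bounded from $\|\cdot\|_{s,2}$ to $\|\cdot\|_{(s)}$.

Now we use the arithmetic of $\beta$. On the mode $e^{i(l\varphi+j\vartheta)}$, the operator $\partial_\vartheta D^{-1}$ is multiplication by $j/(l\beta+j)$. This equals $1$ when $l=0$. When $l\ne0$, (3) bounds it by $16j^2/\beta$. Hence
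$$\|\partial_\vartheta D^{-1}h-\langle h\rangle\|_s\le\frac C\beta\|h\|_{s,2},\qquad\|D^{-1}h\|_s\le C\|h\|_{s,2}.\tag{15}$$
The two derivatives lost here are the two gained in Lemma 4.

We also have $\|V-V_*\|_s\le C\|v-\mu_*\|_{s+2}$ and $1/\beta\le C\varepsilon$. Together with (15) and Lemma 4, these give
$$\|(L-L_0)y\|_{s,2}\le C(r_0+\varepsilon)\|y\|_{(s)}+C|u|_{s+2}\|y\|_{(s_0)} .$$
For $s=s_0$ the last term can be omitted. The constants here do not depend on $C_0$.

Only finitely many $s$ occur. So we can fix $r_0$ such that, for small $\varepsilon$, the series
$$\mathcal R\sum_{j\ge0}\big((L_0-L)\mathcal R\big)^j$$
converges as in (10) for all of them. Its sum is a right inverse of $L$. The resulting solution of (13) satisfies
$$\|y\|_{(s)}\le C\big(\|F(u)\|_{s+2}+|u|_{s+3}\|F(u)\|_{s_0+2}\big)\qquad(s\ge s_0).$$

It remains to estimate $\dot u$. By (15), $\|\xi\|_s\le C(\|I\|_s+\|y\|_{(s+1)})$. The identities
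$$\mathcal L\xi=-\mathcal P\operatorname{div}Y+J\nabla h,\qquad\beta\partial_\varphi\xi=\mathcal L\xi+J\xi-\partial_\vartheta\xi$$
bound $\mathcal L\xi$ and $\beta\partial_\varphi\xi$ uniformly in $\beta$. Hence $\dot K$ and $\beta\partial_\varphi\dot K$ cost at most two more derivatives than $y$, while $\dot v$ costs $p$ more.

Since $d\ge s_0+p+3$, the first estimate of the lemma follows, including the case $s<s_0$. The second follows from (14). The series converges uniformly on $\mathcal O$ at the index $s_0$, and its terms are continuous in $u$. This gives continuity in a low norm, and the same argument at any fixed index up to $d$ gives the stated continuity. ∎

**Proposition 7:** *For all small $\varepsilon$ in our sequence, $F(u)=0$ has a solution $u\in\mathcal O$ with $\kappa=0$. Its first moment satisfies*
$$\mathfrak m(\varphi):=\int_BK(\varphi,z)\,w(z)\,dz=-\varepsilon^{1/2}\big((c_0,0)+o(1)\big)\quad\text{in }C^6(\mathbb T).\tag{16}$$

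**Proof:** *An approximate solution.* Put $\sigma=\varepsilon^{1/2}$, and let $\nu$ be a parameter with $|\nu|\le\varepsilon^{1/4}$. Put $\mu=(1+\nu)\mu_*$. Let $\chi_\nu$ be the function in the modes $\pm1$ with $\partial_\vartheta\chi_\nu=U+\nu U_1$. By Lemma 5(a),
$$\big(1-(1+\nu)\mathcal T\big)\partial_\vartheta\chi_\nu-\nu\kappa_*z_1=-\nu^2\mathcal TU_1 .\tag{17}$$
Take
$$\tilde K=\mathrm{id}+\sigma J\nabla\chi_\nu,\qquad v=\mu,\qquad b=b(\mu),\qquad\kappa=(\sigma\nu\kappa_*,0).$$
Let $Z=(J\nabla H_u)\circ\tilde K$ for these data, computed with $\rho$ and $\rho'$ omitted.

Regard $\partial_\vartheta\tilde K-\langle Z\rangle$ as a function of $\sigma$, with $\nu$ fixed. It vanishes at $\sigma=0$, by (4) and (11). By the averages of (7) and (8), its derivative there is $J\nabla$ applied to the left side of (17). Hence
$$\partial_\vartheta\tilde K-\langle Z\rangle=O(\sigma\nu^2+\sigma^2)=O(\varepsilon).$$

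Let $u_0$ consist of the same $v,b,\kappa$ and of
$$K_0=\tilde K+\beta^{-1}\partial_\varphi^{-1}(Z-\langle Z\rangle).$$
Then $DK_0=Z+O(\varepsilon)$, and $(J\nabla H_{u_0})\circ K_0=Z+O(\varepsilon)$ by Lemma 4. Also $\det\nabla K_0=1+O(\sigma^2+1/\beta)$. Therefore
$$\|F(u_0)\|_0\le C_1\varepsilon,\qquad|u_0|_{51d}\le C_1,$$
and $u_0$ depends continuously on $\nu$. Take $C_0$ larger than the resulting bound on $\beta\|\partial_\varphi K_0\|_{2d}$ by at least one. Then for small $\varepsilon$, $u_0$ lies in $\mathcal O$ at a fixed distance from its boundary.

*The iteration.* Extension in $z$, followed by mollification and averaging over rotations, gives smoothing operators $S_\theta$ for $\theta\ge1$. They commute with $\partial_\varphi$ and preserve radial functions. We let them act as the identity on $b$ and $\kappa$. For $s\le s'$,
$$|S_\theta y|_{s'}\le C\theta^{s'-s}|y|_s,\qquad|y-S_\theta y|_s\le C\theta^{s-s'}|y|_{s'}.$$
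With $\dot u_j$ the correction that Lemma 6 assigns to $u_j$, define
$$\theta_0=(C_1\varepsilon)^{-1/(20d)},\qquad\theta_{j+1}=\theta_j^{3/2},\qquad u_{j+1}=u_j+S_{\theta_j}\dot u_j .$$
We claim that $u_j\in\mathcal O$ and that
$$\|F(u_j)\|_0\le\theta_j^{-20d},\qquad1+|u_j|_{51d}\le\theta_j^{5d}.\tag{18}$$

This holds for $j=0$. Assume it up to $j$. By (12) and Lemma 6, both $\|F(u_j)\|_{50d}$ and $|\dot u_j|_{49d}$ are at most $C\theta_j^{5d}$. Interpolation gives $\|F(u_j)\|_{2d}\le C\theta_j^{-19d}$, and so $|\dot u_j|_d\le C\theta_j^{-19d}$. Consequently
$$|u_{j+1}-u_j|_{2d}\le C\theta_j^{-18d},\qquad|u_{j+1}-u_j|_{51d}\le C\theta_j^{7d}.$$
The first of these bounds is summable with a small sum, so $u_{j+1}\in\mathcal O$. By Lemma 6 and (12),
$$\|F(u_{j+1})\|_0\le C\big(\|F(u_j)\|_d^2+\theta_j^{-48d}|\dot u_j|_{49d}+|\dot u_j|_d^2\big)\le C\theta_j^{-38d}.$$
When $\theta_0$ is large, these estimates give (18) for $j+1$.

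The $u_j$ therefore converge in $|\cdot|_{2d}$, uniformly in $\nu$. The limit $u$ satisfies
$$F(u)=0,\qquad|u-u_0|_{2d}\le C\varepsilon^{9/10}.\tag{19}$$
It obeys the two inequalities defining $\mathcal O$, and only these are meant in the statement and used below. Each $u_j$ is continuous in $\nu$, and hence so is $u$.

Since $w$ is radial and $\nabla w_\mu=-V_\mu z$, (19) and integration by parts give
$$\mathfrak m=\sigma\int_B(J\nabla\chi_\nu)\,w_\mu+O(\varepsilon^{9/10})=-\sigma\int_BV_\mu(\partial_\vartheta\chi_\nu)\,z+O(\varepsilon^{9/10}).$$
This proves (16), uniformly in $\nu$.

*Removal of the forcing.* By (19), $\kappa_1=\sigma\nu\kappa_*+O(\varepsilon^{9/10})$. At $\nu=\pm\varepsilon^{1/4}$ the first term is $\pm\kappa_*\varepsilon^{3/4}$. So $\kappa_1$ changes sign, and we fix a value of $\nu$ at which $\kappa_1=0$.

The other component vanishes because the forcing can do no net work over a period. In the original variables, $\varpi$ is transported by $J\nabla(\Psi_a+G_a\varpi+\ell)$, where
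$$\ell=\delta\varepsilon^2\,\kappa\cdot\zeta,\qquad\zeta=\varepsilon^{-1}R_{-\alpha t}A^{-1}q .$$
Thus $\int(\Psi_a+G_a\varpi+\ell)\,\partial_t\varpi\,dq=0$. Since $G_a$ is symmetric, this says that
$$\frac d{dt}\int\big(\Psi_a+\tfrac12G_a\varpi\big)\varpi\,dq=-\int\ell\,\partial_t\varpi\,dq .$$
Integrating over a period gives $\iint(\partial_t\ell)\,\varpi\,dq\,dt=0$.

Now $\partial_t\ell=\alpha\delta\varepsilon^2\,(J\kappa)\cdot\zeta$, so $(J\kappa)\cdot\langle\mathfrak m\rangle=0$. As $\kappa_1=0$, this reads $\kappa_2\langle\mathfrak m_1\rangle=0$. By (16), $\kappa_2=0$. ∎

## §6 Chaos without stirring

**Theorem 8** (Stationary boundaries): *Let $k\ge3$. Every fluid region with at least $4k+16$ holes carries a time-periodic Euler flow with stationary boundaries such that:*

1. *the velocity and the vorticity are $C^k$ in space and time;*
2. *the period map has a hyperbolic fixed point with a transverse homoclinic point, and so it has a horseshoe and positive topological entropy;*
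3. *the vorticity equals $2$ outside a disc of arbitrarily small radius, and is arbitrarily $C^k$-close to $2$.*

*Such flows also exist in some simply connected regions with real-analytic boundary.*

**Proof:** Take a flexible family from Lemma 2, a value of $\lambda$ from Lemma 3, and the solutions given by Proposition 7. By §4, each of them defines an Euler flow of period $2\pi/\alpha$ in $M_a$, with $a\to a_\lambda$ as $\varepsilon\to0$.

The maps $K$ and the functions $v$ are bounded in $H^{2d}$. The zero extension of $w=(1-r^2)^{k+1}v$ is $C^k$. Hence $\varpi$ is $C^k$, it is supported within $O(\varepsilon)$ of $q_0$, and
$$\|\varpi\|_{C^k}\le C\delta\varepsilon^{-k}\to0 .$$
This proves 1 and 3.

On a fixed neighborhood of the loop $\gamma$ of Lemma 3, Taylor's formula gives
$$\begin{aligned}G_a\varpi(t,q)&=\delta\varepsilon^2\int_BG_a\big(q,\varepsilon AR_\varphi K(\varphi,z)\big)\,w(z)\,dz\\&=\delta\varepsilon^2\Big[G_a(q,q_0)\int_Bw+\varepsilon\,\nabla'G_a(q,q_0)\cdot AR_\varphi\mathfrak m(\varphi)+O(\varepsilon^2)\Big].\end{aligned}$$
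The first term in the bracket does not depend on time. By (16), the second has size $\varepsilon^{3/2}$ and dominates the remainder. Using (2), we can write the stream function near $\gamma$ as
$$\Psi^\varepsilon(q)+\eta_\varepsilon\Big(\operatorname{Re}\big(e^{i\alpha t}\Theta(q)\big)+o(1)\Big),\qquad\eta_\varepsilon=-c_0\,\delta\varepsilon^{7/2}.$$
Here $\Psi^\varepsilon$ is autonomous and tends to $\Psi_{a_\lambda}$, the error is periodic in $t$, and all limits hold in $C^6$.

Each $\Psi^\varepsilon$ has a homoclinic loop, and these loops converge to $\gamma$. We apply Melnikov's theorem ([GH], §4.5). Measure the splitting of the stable and unstable manifolds, as a function of the phase $t_0$, by the difference of the values of $\Psi^\varepsilon$ on a transversal. Up to sign it equals $\eta_\varepsilon$ times the Melnikov function, with an error $O(\eta_\varepsilon^2)$ in $C^1$. The error is uniform in $\varepsilon$, because the Hamiltonians converge in $C^6$ and the saddle is hyperbolic.

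The Melnikov functions converge in $C^1$ to
$$\int_{-\infty}^\infty\dot\gamma(t)\cdot\nabla\operatorname{Re}\big(e^{i\alpha(t+t_0)}\Theta\big)(\gamma(t))\,dt=\operatorname{Re}\big(e^{i\alpha t_0}\mathcal I\big).$$
By Lemma 3 this function has simple zeros. So for small $\varepsilon$ the two manifolds cross transversally. The Smale–Birkhoff theorem ([GH], §5.3) now gives a horseshoe for an iterate of the period map, which proves 2. ∎

## §7 Discussion and Questions

The flows of Theorem 8 have two parts. In the core, the vorticity varies and the period map is conjugate to an irrational rotation. Outside it, the vorticity is constant and the map has a horseshoe. This is consistent with the zero entropy theorems of [BS] and [Bd1], since the vorticity has an open set of critical points. It also shows that the steadiness of flows with constant vorticity is fragile: some of them are $C^k$-limits of chaotic periodic flows.

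A stationary boundary is the simplest finite order stirring protocol, so Theorem 8 also covers the case of such protocols in Question 4 of [Bd1]. The horseshoe stretches material lines exponentially, with no energy supplied to the fluid. On the other hand, Theorem 1 shows that periodic Euler flows do have dynamical restrictions. The one found here is that the period map is analytic on any invariant open set where it has a dense orbit.

We close with three questions that our method leaves open.

**Question 2:** *Does Theorem 8 hold with $k=\infty$?*

Our vorticity meets its constant value to finite order at the edge of the core. Each further order uses more Taylor coefficients of the background, and this is why the number of holes grows with $k$.

**Question 3:** *Does every planar region, and in particular the round disc, carry a chaotic time-periodic classical Euler flow?*

In the disc the only background is a rigid rotation, so the averaging in (4) gives nothing.

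**Question 4:** *Can the period map of an Euler flow with stationary boundaries have positive metric entropy? Can its renormalized iterates approximate every area-preserving map of the disc?*

The second property holds for the return maps of certain steady three-dimensional Euler flows ([BFP]). Theorem 1 excludes exact realization of all dynamics, but not this approximate form.
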